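\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\TT}{\mathcal T}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Span}{span}

\title{The optimal sample size for approximating moments of marginals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a random vector in $\R^n$ of norm $O(\sqrt n)$ whose marginals have bounded $q$th moments. For all $1\le p\le q$ and all small $\eps$, we determine up to constant factors how many samples are needed for the empirical $p$th moments of all marginals to be accurate within $\eps$. For $p\ge2$ and fixed $\eps$, the answer is $O(n^{p/2})$ exactly when $q>p$; Vershynin proved this bound for $p>2$ and $q=4p$. For covariance matrices, every $q>2$ gives the rate $\sqrt{n/N}$. We also prove a dimension-free estimate for unbounded vectors. For $p=2$ it is a version of Tikhomirov's theorem without the logarithmic factor.
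\end{abstract}

\maketitle

\section{Introduction}

\subsection{The sampling problem}

Let $X_1,\dots,X_N$ be independent random vectors in $\R^n$ and let $p\ge1$. We are interested in the largest error made when the $p$th moment of a marginal is replaced by its empirical version,
\[
D_N=\sup_{\|x\|_2\le1}\Bigl|\frac1N\sum_{i=1}^N\bigl(|\ip{X_i}{x}|^p-\E|\ip{X_i}{x}|^p\bigr)\Bigr| .
\]
For $p=2$ this is the error of the sample covariance matrix in operator norm. The problem is to find the sample size that guarantees $D_N\le\eps$ when, for some $q\ge p$,
\begin{equation}\label{hyp}
\|X_i\|_2\le K\sqrt n\ \text{ a.s.},\qquad (\E|\ip{X_i}{x}|^q)^{1/q}\le L\ \text{ for all unit vectors }x .
\end{equation}

For $q=p\ge2$ and fixed $\eps$, a sample of size $O(n^{p/2}\log n)$ is enough by theorems of Rudelson \cite{R} and of Gu\'edon and Rudelson \cite{GR}; see \cite{K,DKM} for more general index sets. Adamczak et al.\ \cite{ALPT} showed that subexponential distributions need no logarithm, and sharp subgaussian bounds are given in \cite{ACS}. Vershynin \cite{V1} obtained the bound $O(n^{p/2})$ for $p>2$ from \eqref{hyp} with $q=4p$.

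The case $p=2$ was pursued in \cite{V2,MP,GLPT}. Tikhomirov \cite{T} then proved for all $q>2$ that $N\ge2n$ i.i.d.\ isotropic vectors, not necessarily bounded, satisfy
\begin{equation}\label{tikh}
D_N\le C_{q,L}\Bigl[\frac1N\max_{i\le N}\|X_i\|_2^2+\Bigl(\frac nN\Bigr)^{1-2/q}\log^4\frac Nn+\Bigl(\frac nN\Bigr)^{1/2}\Bigr]
\end{equation}
with probability at least $1-1/n$. He left open whether the logarithm, which matters for $q\le4$, can be removed. Abdalla and Zhivotovskiy \cite{AZ} gave a dimension-free version for $q>4$.

Logarithmic oversampling can also be avoided by changing the estimator \cite{Me,ORT}, or by giving up the independence of the points \cite{PT,DK}. This paper concerns the ordinary average of an independent sample.

\subsection{The optimal sample size: Main result}

For $1\le p\le q<\infty$, $n\ge2$ and $0<\eps\le1$, put
\[
N_*=\frac n{\eps^2}+\frac{n^{p/2}\log n}{\eps\,\log\bigl(1+\eps n^{(q-p)/2}\bigr)} .
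\]

\begin{theorem}[Optimal sample size]\label{main}
There are $C=C_{K,L,p,q}$ and $c=c_{p,q}>0$ with the following properties.

{\rm(i)} If independent random vectors $X_i$ in $\R^n$ satisfy \eqref{hyp} and $N\ge CN_*$, then $\E D_N\le\eps$.

{\rm(ii)} If $\eps\le c$ and $N\le cN_*$, then there are i.i.d.\ random vectors in $\R^n$ satisfying \eqref{hyp} with $K=L=1$ for which $\E D_N>\eps$ and $\PP\{D_N>\eps\}\ge c$.
\end{theorem}

\begin{remarks}
1. Dividing $\eps$ by $a\ge1$ multiplies $N_*$ by at most $a^2$. So by Markov's inequality, $N\ge C\delta^{-2}N_*$ gives $D_N\le\eps$ with probability at least $1-\delta$.

2. For $q>p$, concavity of the logarithm gives $N_*\le\eps^{-2}\bigl(n+\frac{2}{q-p}n^{p/2}\bigr)$. Thus $4p$ can be replaced in \cite[Theorem 1.1]{V1} by any $q>p$. It cannot be replaced by $p$, since $N_*\asymp\eps^{-2}n^{p/2}\log n$ for $q=p\ge2$.

3. For $p\ge2$ and $q>2p-2$ we have $N_*\asymp_{p,q}n/\eps^2+n^{p/2}/\eps$, as for a Gaussian sample. In particular, $O(n/\eps^2)$ samples estimate the covariance matrix for every $q>2$. For $2<q\le 4$, the bound \eqref{tikh} gives $n\eps^{-q/(q-2)}$ times a power of $\log(1/\eps)$.
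\end{remarks}

\subsection{Unbounded distributions}

The dimension enters our argument only through the size of $\|X_i\|_2$. This leads to a statement in which neither the vectors nor the dimension are bounded.

\begin{theorem}[Unbounded distributions]\label{unbdd}
Let $2\le p<q$, and let $n\ge2$ be a real number. Suppose that independent random vectors $X_i$ in a Euclidean space of any finite dimension satisfy
\[
(\E|\ip{X_i}{x}|^q)^{1/q}\le L\ \text{ for all unit vectors }x,\qquad(\E\|X_i\|_2^q)^{1/q}\le L\sqrt n .
\]
Then
\[
\E D_N\le C_{p,q}\Bigl[\frac1N\,\E\max_{i\le N}\|X_i\|_2^p+L^p\Bigl(\frac nN\Bigr)^{\min(1/2,\,1-p/q)}\Bigr].
\]
\end{theorem}

\begin{remarks}
1. In $\R^n$ the second assumption follows from the first by Minkowski's inequality. So for $p=2$ we obtain \eqref{tikh}, in expectation, without the logarithm. This includes the endpoint $q=4$. If the $L_q$ and $L_2$ norms of the marginals are equivalent, the same inequality allows us to take for $n$ twice the effective rank $\operatorname{tr}\Sigma/\|\Sigma\|$ of $\Sigma=\E X_iX_i^T$.

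2. The exponent cannot be increased. For $1/2$ this follows from the central limit theorem. For $1-p/q$, let $X_i\in\R$ equal $b$ with probability $b^{-q}=k/N$ and vanish otherwise, where $k$ is large and fixed. Then $\E D_N\asymp\sqrt k\,b^p/N$, while the first term of the bound is at most $b^p/N=k^{-p/q}N^{p/q-1}$.
\end{remarks}

The next result extends \cite[Theorem 1.2]{V1} from $q=4p$ to all $q>p$.

\begin{corollary}[Norms of random matrices]\label{norms}
Let $2\le p<q$. Let $A$ be a matrix with independent rows $X_1,\dots,X_N$ such that $(\E|\ip{X_i}{x}|^q)^{1/q}\le L$ for all unit vectors $x$. Then
\[
\E\|A\|_{\ell_2\to\ell_p}^p\le C_{p,q}\bigl(L^pN+\E\max_{i\le N}\|X_i\|_2^p\bigr).
\]
\end{corollary}

\subsection{Heuristics of the proof}

As in \cite{B,ALPT,V1}, the main task is to count the coefficients $|\ip{X_i}{x}|$ that exceed a level $t$, uniformly in $x$. We do this by adding Gaussian noise to $x$. The device comes from PAC-Bayesian margin bounds \cite{LS}, and it has been applied to random matrices and tensors in \cite{CG,Z}.

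Let $K=L=1$. At level $t$, the noise makes the sphere behave like a set of $e^d$ points, where $d\approx(n/t^2)\log t$. A fixed $x$ has at most $\mu=Nt^{-q}$ large coefficients on average, and their number has Poisson tails. For $\mu\ll d$ the largest count should therefore be about $d/\log(d/\mu)$. When $p>2$ and $N\approx n^{p/2}$, the decisive levels are $t\approx\sqrt n$. There $d\approx\log n$ and $\mu\approx n^{-(q-p)/2}$, so the two logarithms cancel as soon as $q>p$.

The contributions of the dyadic levels form geometric series, except when $p=2$ or $q=2p-2$. In each of these cases we make the levels summable by projecting onto a nested family of convex sets.

\subsection{Organization of the paper}

Section \ref{s:smooth} contains two smoothing lemmas, and Section \ref{s:level} applies them to a single level. Sections \ref{s:two} and \ref{s:crit} treat the two exceptional cases. The upper bounds are assembled in Section \ref{s:upper}, where Theorem \ref{dev} gives the most precise one. The lower bound is proved in Section \ref{s:lower}.

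We write $a\lesssim b$ if $a\le C_{p,q}b$, and $a\asymp b$ if $a\lesssim b\lesssim a$. The Euclidean unit ball is $B$. The letter $g$ denotes a standard Gaussian vector, $\gamma,\gamma_i$ denote standard normal variables, and $r_i$ denote random signs. All of these are independent of each other and of the sample. Symmetrization, contraction, Gaussian concentration and Gaussian comparison are used in their standard forms \cite{LT}.

\section{Gaussian smoothing}\label{s:smooth}

In Sections \ref{s:smooth}--\ref{s:crit} we fix real numbers $1\le p\le q$, $n\ge2$ and $K\ge1$. The vectors $X_i$ are independent, take values in a Euclidean space of any finite dimension, and satisfy
\begin{equation}\label{H}
\|X_i\|_2\le M:=K\sqrt n,\qquad\sup_{x\in B}\E|\ip{X_i}{x}|^q\le1,\qquad\E\|X_i\|_2^q\le n^{q/2}.
\end{equation}
We use the Gaussian case of the Donsker--Varadhan inequality: if $h$ is measurable and bounded above, then for all $x$ and all $\sigma>0$,
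\begin{equation}\label{DV}
\E_gh(x+\sigma g)\le\frac{\|x\|_2^2}{2\sigma^2}+\log\E_ge^{h(\sigma g)} .
\end{equation}
It follows by changing the Gaussian density and applying Jensen's inequality.

\begin{lemma}[Positive sums]\label{pos}
Let $f:[0,\infty)\to[0,1]$ be nondecreasing, let $\sigma,\lambda>0$, and put $\nu=\sup_{x\in B}\sum_i\E f(|\ip{X_i}{x+\sigma g}|)$. There is a random variable $\xi\ge0$ with $\E\xi\le1$ such that
\[
\sup_{x\in B}\sum_if(|\ip{X_i}{x}|)\le\frac2\lambda\bigl(\sigma^{-2}+e^\lambda\nu+\xi\bigr).
\]
\end{lemma}

\begin{proof}
Let $h(y)=\lambda\sum_if(|\ip{X_i}{y}|)-e^\lambda\sum_i\E f(|\ip{X_i}{y}|)$. Since $e^{\lambda f}\le1+e^\lambda f$, we have $\E e^{h(y)}\le1$ for every fixed $y$. Hence $\xi=\log_+\E_ge^{h(\sigma g)}$ has mean at most $1$. By the symmetry of $g$ and the monotonicity of $f$,
\[
f(|\ip{X_i}{x}|)\le2\,\E_gf(|\ip{X_i}{x+\sigma g}|).
\]
Now apply \eqref{DV}.
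\end{proof}

For sums with signs, we remove the noise by integrating along the heat flow. A related use of successive smoothing appears in \cite{LN}.

\begin{lemma}[Signed sums]\label{signed}
Let $v_i$ be fixed vectors, let $\psi_i\in C^2(\R)$ have bounded second derivatives, and let $T\subset2B$ and $0<\sigma\le1$. Put
\[
V=\sup_{x\in T,\ 0<s\le\sigma}\ \sum_i\E_g\bigl[\psi_i^2+\sigma^4\|v_i\|_2^4(\psi_i'')^2\bigr](\ip{v_i}{x+sg}).
\]
Then, for $\zeta_i=r_i$ as well as for $\zeta_i=\gamma_i$,
\[
\E\sup_{x\in T}\Bigl|\sum_i\zeta_i\psi_i(\ip{v_i}{x})\Bigr|\le\frac{8\sqrt V}\sigma .
\]
\end{lemma}

\begin{proof}
Let $h_i$ be functions of polynomial growth, let $0<s\le1$, and suppose that $\sum_i\E_gh_i(x+sg)^2\le U$ on $T$. The functions $h_\pm=\pm\lambda\sum_i\zeta_ih_i-\frac{\lambda^2}2\sum_ih_i^2$ are bounded above, and $\E_\zeta e^{h_\pm}\le1$ pointwise. By \eqref{DV} and Jensen's inequality, with $\lambda=1/(s\sqrt U)$,
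\begin{equation}\label{onestep}
\E\sup_{x\in T}\Bigl|\sum_i\zeta_i\E_gh_i(x+sg)\Bigr|\le\frac{2s^{-2}+\log2}\lambda+\frac{\lambda U}2\le\frac{4\sqrt U}s .
\end{equation}
Gaussian integration by parts gives
\[
\psi_i(\ip{v_i}{x})=\E_g\psi_i(\ip{v_i}{x+\sigma g})-\int_0^\sigma s\,\|v_i\|_2^2\,\E_g\psi_i''(\ip{v_i}{x+sg})\,ds .
\]
Apply \eqref{onestep} to the first term with $U=V$, and under the integral with $U=V/\sigma^4$. Each of the two terms contributes at most $4\sqrt V/\sigma$.
\end{proof}

\section{The contribution of one level}\label{s:level}

For $t>0$ define
\begin{gather*}
k(t)=\sup_{x\in B}\#\{i:|\ip{X_i}{x}|>t\},\\
\mu(t)=Nt^{-q},\qquad m(t)=M^2/t^2,\qquad d(t)=m(t)\bigl(1+\log_+(t/K)\bigr).
\end{gather*}
The noise we use at level $t$ has size $\sigma_t=(8q\,d(t))^{-1/2}$. Put $v=M^2/\|X_i\|_2^2\in[1,\infty]$. The Gaussian tail bound and \eqref{H} give
\begin{equation}\label{noise}
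\PP\{\sigma_t|\ip{X_i}{g}|>t/2\}\le2\,\E e^{-qv(1+\log_+(t/K))}\le2(K/t)^q\,\E v^{-q/2}\le2t^{-q}.
\end{equation}

\begin{lemma}[Number of large coefficients]\label{count}
For all $t,\lambda>0$ there is $\xi\ge0$ with $\E\xi\le1$ such that
\[
k(t)\lesssim\frac{d(t)+e^\lambda\mu(t)+\xi}\lambda .
\]
This holds also if $0<K<1$ in \eqref{H}.
\end{lemma}

\begin{proof}
Use Lemma \ref{pos} with $f=\one_{(t,\infty)}$ and $\sigma=\sigma_t$. By \eqref{noise} and Markov's inequality, $\nu\le(2^q+2)\mu(t)$. The condition $K\ge1$ has not been used.
\end{proof}

The Gaussian and Poisson regimes are described together by the function
\[
\Psi(d,\mu)=\frac d{\log(1+\sqrt{d/\mu})} .
\]
It is homogeneous of degree one and increasing in each variable. Since $s/(1+s)\le\log(1+s)\le s$,
\begin{equation}\label{psi1}
\sqrt{d\mu}\le\Psi(d,\mu)\le\sqrt{d\mu}+d .
\end{equation}
Since $\log(1+\sqrt a\,s)\le(1+\log a)\log(1+s)$ for $a,s\ge1$,
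\begin{equation}\label{psi2}
\Psi(d,a\mu)\le(1+\log a)\,\Psi(d,\mu)\qquad\text{if }a\ge1\text{ and }a\mu\le d .
\end{equation}

Fix a smooth even function $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. Let
\[
\varphi_t(u)=|u|^p\chi(u/t),\qquad\psi_t=\varphi_{2t}-\varphi_t,\qquad\TT=\{K,2K,4K,\dots\}\cap[K,M].
\]
We call the elements of $\TT$ \emph{levels}. We have
\begin{equation}\label{decomp}
|u|^p=\varphi_K(u)+\sum_{t\in\TT}\psi_t(u)\qquad\text{for }|u|\le M .
\end{equation}
Also $|\varphi_t'(u)|\lesssim\min(|u|,t)^{p-1}$ for $u\ne0$. If $0<a\le b$, then $\psi=\varphi_b-\varphi_a$ is smooth, vanishes unless $a<|u|<2b$, and satisfies $|\psi(u)|+u^2|\psi''(u)|\lesssim|u|^p$. For a function $\psi$ we write
\[
S(\psi)=\E\sup_{x\in B}\Bigl|\sum_ir_i\psi(\ip{X_i}{x})\Bigr| .
\]

\begin{lemma}[One level]\label{level}
For $t\in\TT$ we have $S(\psi_t)\lesssim t^p\,\Psi(d(t),\mu(t))$.
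\end{lemma}

\begin{proof}
Write $d=d(t)\ge1$ and $\mu=\mu(t)$. If $\mu\le d$, use $S(\psi_t)\lesssim t^p\,\E k(t)$ and Lemma \ref{count} with $\lambda=\log(1+\sqrt{d/\mu})$. Since $e^\lambda\mu\le2d$, this gives the claim.

If $\mu>d$, condition on the sample and apply Lemma \ref{signed} with $T=B$ and $\sigma=\sigma_t\le t/M$. The function in square brackets there is $\lesssim t^{2p}\one_{\{|u|>t\}}$. Therefore
\[
V\lesssim t^{2p}\Bigl(k(t/2)+\sum_i\PP_g\{\sigma_t|\ip{X_i}{g}|>t/2\}\Bigr).
\]
By \eqref{noise} and Lemma \ref{count} with $\lambda=1$, we get $\E V\lesssim t^{2p}\mu$. Thus $S(\psi_t)\lesssim t^p\sqrt{d\mu}$, and \eqref{psi1} finishes the proof.
\end{proof}

\begin{lemma}[Small coefficients]\label{bottom}
We have $S(\varphi_K)\lesssim\sqrt{nN}\,K^{(p-q/2)_+}+nK^p$.
\end{lemma}

\begin{proof}
Put $Y_i=\|X_i\|_2/\sqrt n\le K$, and ignore the indices with $X_i=0$. If $\E|Z|^q\lesssim1$, then
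\begin{equation}\label{trunc}
\E\min(|Z|,K)^{2p}\lesssim K^{(2p-q)_+}.
\end{equation}
This applies to $Z=Y_i$, and to $Z=\ip{X_i}{x+g/\sqrt n}$ for $x\in B$.

Condition on the sample, and split the $i$th summand using $\varphi_K=\varphi_{Y_i}+(\varphi_K-\varphi_{Y_i})$. The function $\varphi_{Y_i}$ has Lipschitz constant $\lesssim Y_i^{p-1}$. By the contraction principle, these parts contribute at most a constant times
\[
\E\Bigl\|\sum_ir_iY_i^{p-1}X_i\Bigr\|_2\le\Bigl(n\sum_i\E Y_i^{2p}\Bigr)^{1/2}\lesssim\sqrt{nN}\,K^{(p-q/2)_+}.
\]
To the functions $\varphi_K-\varphi_{Y_i}$ we apply Lemma \ref{signed} with $\sigma=n^{-1/2}$. They vanish for $|u|\le Y_i=\sigma\|X_i\|_2$, so the function in square brackets is $\lesssim\min(|u|,K)^{2p}$. Hence
\[
V\lesssim\sup_{x\in B}\sum_i\min(|\ip{X_i}{x}|,K)^{2p}+\sum_iY_i^{2p}.
\]
Use \eqref{trunc} and Lemma \ref{pos} with $f(u)=\min(u/K,1)^{2p}$, $\sigma=n^{-1/2}$ and $\lambda=1$. We obtain $\E V\lesssim nK^{2p}+NK^{(2p-q)_+}$, and $8\sqrt{n\,\E V}$ is of the required order.
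\end{proof}

We call a level $t$ \emph{dense} if $\mu(t)>m(t)\log n$, and \emph{sparse} otherwise. All levels satisfy $d(t)\le2m(t)\log n$. So for a dense level, Lemma \ref{level} and \eqref{psi1} give $S(\psi_t)\lesssim\Gamma(t)$, where
\begin{equation}\label{Gamma}
\Gamma(t):=t^p\sqrt{d(t)\mu(t)}=M\sqrt N\;t^{p-1-q/2}\sqrt{1+\log(t/K)} .
\end{equation}

\section{The Euclidean norm of the large coefficients}\label{s:two}

For $p=2$, Lemma \ref{level} allows each of the high levels to contribute $M^2$. We show that all of them together contribute only $O(M^2)$.

\begin{proposition}[Large coefficients]\label{large}
Let $q>2$, $\kappa=(q-2)/3$ and $\rho=N/(nK^q)$. Let $b_0$ be the smallest of the numbers $2,4,8,\dots$ with $b_0^\kappa\ge\rho$, and put $t_0=Kb_0$. Then
\[
\E\sup_{x\in B}\sum_i\ip{X_i}{x}^2\,\one_{\{|\ip{X_i}{x}|>t_0\}}\lesssim M^2 .
\]
\end{proposition}

\begin{proof}
We may assume that $t_0\le M$. Sums over $t$ in this proof run over $\TT_0=\{t\in\TT:t\ge t_0\}$. To each $t\in\TT_0$ we attach $b=t/K$ and $\lambda=\kappa\log b\gtrsim1$. Since $\mu(t)=\rho\,b^{-3\kappa}m(t)$,
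\begin{equation}\label{small}
e^\lambda\mu(t)\le b^{-\kappa}m(t).
\end{equation}

\emph{Step 1: A weak $\ell_2$ bound.} By Lemma \ref{count} and \eqref{small}, $k(t/4)\lesssim m(t)+\xi_t$ with $\E\xi_t\le1$. So $W=\max_{t\in\TT_0}t^2k(t/4)$ satisfies
\[
\E W\lesssim M^2+\sum_tt^2\lesssim M^2 .
\]
If $t_0/4\le s<M$, then the largest $t\in\TT_0$ with $t\le4s$ exceeds $s/2$. Thus $k(s)\le4W/s^2$ for all $s\ge t_0/4$. Consequently,
\begin{equation}\label{weak}
\#\{i:|\ip{X_i}{y}|>t/2\}\le16\,W\|y\|_2^2/t^2\qquad\text{for }y\in2B,\ t\in\TT_0 .
\end{equation}

\emph{Step 2: Short vectors.} Given $x\in B$, put
\[
u_i=|\ip{X_i}{x}|,\qquad I=\{i:u_i>t_0,\ u_i\|X_i\|_2>KM\}.
\]
If $t<u_i\le2t$ for some $t\in\TT_0$ and $i\notin I$, then $\|X_i\|_2\le M/b$. Let $k'(t)$ be the quantity $k(t)$ for the vectors $X_i\one_{\{\|X_i\|_2\le M/b\}}$. Lemma \ref{count}, with $K/b$ in place of $K$ and $1$ in place of $\lambda$, gives
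\[
\E k'(t)\lesssim m(t)b^{-2}\log b+\mu(t)+1 .
\]
For every $x$, the indices outside $I$ contribute at most $4\sum_tt^2k'(t)$. By \eqref{small}, this has mean $\lesssim M^2$. It remains to bound $\sum_{i\in I}u_i^2$.

\emph{Step 3: Directions spanned by few sample points.} Following \cite{V1}, we condition on a part of the sample and take a net in its span. Fix $t\in\TT_0$. For $J\subset\{1,\dots,N\}$ let $\NN_J$ be a $(1/b)$-net of the unit ball of $\Span(X_i)_{i\in J}$. We choose it as a measurable function of $(X_i)_{i\in J}$, with $|\NN_J|\le(3b)^{|J|}$. Define
\[
\omega_i=\frac1{3b}\Bigl(\frac{\|X_i\|_2}{bM}\Bigr)^q,\qquad
e^{\eta_t}=\sum_J\ \prod_{i\in J}\omega_i\sum_{z\in\NN_J}\exp\bigl(\lambda\,\#\{i\notin J:|\ip{X_i}{z}|>t/2\}\bigr).
\]
The term $J=\emptyset$ shows that $\eta_t\ge0$. Given $(X_i)_{i\in J}$, each exponential has mean at most $\exp(2^qe^\lambda\mu(t))$. By \eqref{H}, $3b\sum_i\E\omega_i\le\mu(t)$. Hence $\E e^{\eta_t}\le\exp(\mu(t)+2^qe^\lambda\mu(t))$. Jensen's inequality and \eqref{small} now give $\E\sum_tt^2\eta_t\lesssim M^2$.

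Keeping only one term in the definition of $\eta_t$, we see that for all $J$ and all $z\in\NN_J$,
\begin{equation}\label{span}
\#\{i:|\ip{X_i}{z}|>t/2\}\le|J|+\frac1\lambda\Bigl(\eta_t+\sum_{i\in J}\log\frac1{\omega_i}\Bigr).
\end{equation}
If $i\in I$ and $u_i>t$, then $M/\|X_i\|_2<bu_i/t$, so
\begin{equation}\label{cost}
\log(1/\omega_i)\le\log(3b)+q\log(b^2u_i/t)\lesssim\lambda u_i/t .
\end{equation}

\emph{Step 4: Nested projections.} For $s>0$ let $I_s=\{i\in I:u_i>s\}$, and let $x_s$ be the orthogonal projection of $x$ onto $\Span(X_i)_{i\in I_s}$. Let $\Lambda\ge2$ be a power of two. Since the subspaces are nested,
\begin{equation}\label{pyth}
\sum_t\|x_t-x_{\Lambda t}\|_2^2=\sum_t\bigl(\|x_t\|_2^2-\|x_{\Lambda t}\|_2^2\bigr)\le\log_2\Lambda .
\end{equation}
Given $t\in\TT_0$, take $J=I_{\Lambda t}$ and choose $z\in\NN_J$ within $1/b$ of $x_{\Lambda t}$. For $i\in I_t$ we have $|\ip{X_i}{x_t}|=u_i>t$. So one of the numbers $|\ip{X_i}{z}|$ and $|\ip{X_i}{x_t-z}|$ exceeds $t/2$. By \eqref{weak}, \eqref{span} and \eqref{cost},
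\[
t^2|I_t|\lesssim t\sum_{i\in I_{\Lambda t}}u_i+t^2\eta_t+W\bigl(\|x_t-x_{\Lambda t}\|_2^2+b^{-2}\bigr),
\]
with a constant that does not depend on $\Lambda$. Sum this over $t$. The left side adds up to at least $\frac14\sum_{i\in I}u_i^2$. The first term on the right adds up to at most $\frac2\Lambda\sum_{i\in I}u_i^2$, so it is absorbed if $\Lambda$ is a large constant. By \eqref{pyth},
\[
\sum_{i\in I}u_i^2\lesssim\sum_tt^2\eta_t+W .
\]
The right side does not depend on $x$ and has mean $\lesssim M^2$.
\end{proof}

\section{The critical exponent $q=2p-2$}\label{s:crit}

In this section $p>2$ and $q=2p-2$, so that the power of $t$ in \eqref{Gamma} vanishes. We treat all dense levels at once. The next lemma is a variant of the main estimate of \cite{GR}. It allows a truncation, and its logarithm does not involve $N$. The use of points of minimal norm in its proof goes back to Talagrand \cite{Ta}; see also \cite{GR,vH}.

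\begin{lemma}[Chaining]\label{chain}
Let $\tau,A>0$ and $w(u)=\min(|u|,\tau)^{p-1}$. Let $v_1,\dots,v_N$ be vectors of norm at most $M$ such that
\[
\sum_iw(\ip{v_i}{y})^2\le A^2\|y\|_2^2\ \text{ for }y\in B,\qquad\sum_i\|v_i\|_2^q\le A^2n^{q/2}.
\]
If $\psi\in C^1(\R)$, $\psi(0)=0$ and $|\psi'|\le w$, then
\[
\E\sup_{x\in B}\Bigl|\sum_ir_i\psi(\ip{v_i}{x})\Bigr|\lesssim AM\sqrt{\log n}.
\]
\end{lemma}

\begin{proof}
By scaling we may take $M=1$. In this proof we abbreviate $x_i=\ip{v_i}{x}$.

\emph{Step 1: The metric.} Define $F$ by $F(0)=0$ and $F'(u)=\bigl(\tau|u|/(\tau+|u|)\bigr)^{p-1}$. Then $F$ is odd and $C^2$, $F''$ is bounded, and $F^2$ is convex. Moreover,
\[
F'\asymp w,\qquad|F(u)|\asymp|u|w(u),\qquad|uF''(u)|\lesssim w(u).
\]
Put $G(T)=\E\sup_{x\in T}\sum_i\gamma_iF(x_i)$. The function $\psi\circ F^{-1}$ has Lipschitz constant $\lesssim1$. By contraction and the oddness of $F$, it suffices to prove that $G(B)\lesssim A\sqrt{\log n}$. Define
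\[
\varrho(x,y)^2=\sum_i(F(x_i)-F(y_i))^2,\qquad\Theta(y)=\sum_iF(y_i)^2,\qquad|y|_z^2=\sum_iw(z_i)^2y_i^2 .
\]
On $B$ we have $\varrho(x,y)\le2A\|x-y\|_2$. Integrating the inequality $F'(u)\lesssim w(s)+F'(u-s)$ gives
\begin{equation}\label{shift}
\varrho(x,y)\lesssim|x-y|_z+\varrho(x-z,y-z).
\end{equation}
On a quarter of the interval between $u$ and $s$ we have $F'\gtrsim w(\max(|u|,|s|))$. This yields the reverse inequality when $y=z$, so
\[
\varrho(x,z)^2\asymp|x-z|_z^2+\Theta(x-z).
\]
The right side is convex in $x$. Hence, for some $C_0=C_0(p)\ge1$, the balls $B(z,\delta)=\{x\in B:\varrho(x,z)\le\delta\}$ satisfy
\begin{equation}\label{convex}
\conv B(z,\delta)\subset B(z,C_0\delta).
\end{equation}
All diameters below refer to $\varrho$.

\emph{Step 2: A covering estimate.} Let $T\subset B$ lie in a Euclidean ball of radius $a\le1$, and let $0<\delta\le A$. We claim that $T$ can be split into $\MM$ sets of diameter at most $\delta$, where
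\begin{equation}\label{cover}
\delta\sqrt{\log\MM}\lesssim\delta+A\bigl(a+a^2\sqrt{\log(nA/\delta)}\bigr).
\end{equation}
It suffices to achieve diameter $\lesssim\delta$. We may assume that $t:=\delta/(aA)\le1$, since otherwise $T$ already has diameter at most $4\delta$.

We use the volume argument behind the dual Sudakov inequality \cite{LT}. Let $U$ be a symmetric convex set with $\PP\{\sigma g\in U\}\ge1/2$. Then $\PP\{\sigma g\in x+U\}\ge\frac12e^{-a^2/2\sigma^2}$ for $x\in aB$. A maximal disjoint family of such translates shows that $2e^{a^2/2\sigma^2}$ translates of $2U$ cover $aB$. So $T$ splits into that many pieces, within each of which all differences lie in $4U$.

First take $U=\{y:\sum_i(|y_i|-t)_+^{2p}\le\delta^2\}$ and $\sigma=t/\sqrt\ell$, where $\ell=C_p\log(nA/\delta)$. This choice is admissible for large $C_p$, because
\[
\E\sum_i(\sigma|\ip{v_i}{g}|-t)_+^{2p}\le A^2n^{q/2}\,\E|\gamma|^{2p}\one_{\{|\gamma|>\sqrt\ell\}}\le\delta^2/2 .
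\]
A difference $y$ of two points of one piece has $\|y\|_2\le2a$ and $y\in4U$. Since $w(2u)\lesssim w(u)$,
\[
\Theta(y)\lesssim t^2\sum_{|y_i|\le8t}w(y_i)^2+\sum_{|y_i|>8t}(|y_i|-4t)^{2p}\lesssim t^2a^2A^2+\delta^2\lesssim\delta^2 .
\]
Now fix a point $z$ in each piece, and split that piece again using $U=\{y:|y|_z\le\delta\}$ and $\sigma=\delta/2A$. This is admissible because $\E|g|_z^2\le A^2$. By \eqref{shift}, points $x,y$ of one new piece satisfy
\[
\varrho(x,y)\lesssim|x-y|_z+\Theta(x-z)^{1/2}+\Theta(y-z)^{1/2}\lesssim\delta .
\]
Altogether $\log\MM\le\log4+a^2\ell/2t^2+2a^2A^2/\delta^2$, which proves \eqref{cover}.

\emph{Step 3: Nested sets.} Put $\delta_j=4A(4C_0)^{-j}$ for $j\ge-1$. Let $j_1$ be the first index with $\delta_{j_1}\le A/\sqrt n$, so that $j_1\lesssim\log n$. For $x\in B$ let $\pi_jx$ be the point of minimal Euclidean norm in $\conv B(x,\delta_j)$. The norms $\|\pi_jx\|_2$ are nondecreasing in $j$ and at most $1$. Therefore the numbers
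\[
a_j(x)=\bigl(\|\pi_{j+2}x\|_2^2-\|\pi_{j-1}x\|_2^2\bigr)^{1/2}\in[0,1]
\]
satisfy $\sum_{j\ge0}a_j(x)^2\le3$.

We construct nonempty sets $B=T_0\supset T_1\supset\dots\supset T_{j_1}$ such that $T_j$ has diameter at most $\delta_j$. We use the following consequence of Gaussian concentration: if a set $T$ of diameter at most $\delta$ is split into $\MM$ nonempty pieces, then some piece $T'$ has $G(T)\le G(T')+\delta\sqrt{2\log\MM}$.

Given $T_j$, let $H$ be the closed convex hull of $\bigcup_{x\in T_j}B(x,\delta_j)$, and let $y$ be its point of minimal norm. For $x\in T_j$ we have $\pi_{j+2}x\in H\subset\conv B(x,\delta_{j-1})$. Hence
\[
\|\pi_{j+2}x-y\|_2^2\le\|\pi_{j+2}x\|_2^2-\|y\|_2^2\le a_j(x)^2 .
\]
Split $T_j$ into at most $j+1$ classes according to the smallest $\alpha\in\{1,\frac12,\dots,2^{-j}\}$ with $\alpha\ge a_j(x)$. Select the class on which $G$ is largest, and call its parameter $\alpha_j$.

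The image of this class under $\pi_{j+2}$ lies in a Euclidean ball of radius $\alpha_j$. Split the image as in Step 2, with $\delta=\delta_{j+1}/2$. By \eqref{convex}, $\varrho(x,\pi_{j+2}x)\le\delta_{j+1}/4$. So the preimages of the pieces within the class have diameter at most $\delta_{j+1}$. Let $T_{j+1}$ be the preimage on which $G$ is largest. Then
\[
G(T_j)-G(T_{j+1})\lesssim\delta_j\sqrt{\log(j+2)}+A\bigl(\alpha_j+\alpha_j^2\sqrt{\log n}\bigr).
\]
Fix $z\in T_{j_1}$. For all $j<j_1$ we have $\alpha_j\le2a_j(z)+2^{-j}$. Thus $\sum_j\alpha_j^2\lesssim1$ and $\sum_j\alpha_j\lesssim\sqrt{j_1}$. Summing over $j$ gives $G(B)-G(T_{j_1})\lesssim A\sqrt{\log n}$.

\emph{Step 4: The last set.} Let $T=T_{j_1}-z\subset2B$. By \eqref{shift} and the Sudakov--Fernique inequality,
\[
G(T_{j_1})\lesssim\E\Bigl\|\sum_i\gamma_iw(z_i)v_i\Bigr\|_2+G(T)\le A+G(T).
\]
Apply Lemma \ref{signed} to $T$ and $F$ with $\sigma=n^{-1/2}$. For $s\ge0$ we have $s^2|F''(u)|\lesssim|F(u)|+s^p$ and $|F(u\pm s)|\lesssim|F(u)|+s^p$. Hence
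\[
V\lesssim\sup_{y\in T}\Theta(y)+n^{-p}\sum_i\|v_i\|_2^{2p}\lesssim\delta_{j_1}^2+n^{-p}A^2n^{q/2}\lesssim A^2/n .
\]
So $G(T)\lesssim A$, and the lemma follows.
\end{proof}

The ratio $\mu(t)/m(t)$ is decreasing, so the dense levels form an initial segment of $\TT$.

\begin{proposition}[Dense levels]\label{dense}
Suppose that a dense level exists, and let $\tau$ be twice the largest one. Then $S(\varphi_\tau)\lesssim M\sqrt{N\log n}$.
\end{proposition}

\begin{proof}
Since $\tau/2$ is dense, $\tau^{q-2}M^2\log n\lesssim N$. In particular $nK^q\lesssim N$. Write $u_i=|\ip{X_i}{x}|$ and put
\[
Q=\sup_{x\in B}\sum_iu_i^q\chi(u_i/\tau),\qquad W=\max_{t\in\TT,\ t\ge\tau}t^2k(t),
\]
with $W=0$ if there is no such level. Use symmetrization, and then Lemma \ref{bottom} and \eqref{Gamma} with $q$ in place of $p$. This gives
\[
\E Q\lesssim N+\sqrt{nNK^q}+nK^q+M\sqrt{N\log n}\sum_{t\in\TT,\ t<\tau}t^{q/2-1}\lesssim N .
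\]
The levels $t\ge\tau$ are sparse, so Lemma \ref{count} with $\lambda=1$ gives $k(t)\lesssim m(t)\log n+\xi_t$ for them. Hence $\E W\lesssim M^2\log n$.

For a unit vector $x$ and $0<a\le1$,
\[
\sum_i\min(au_i,\tau)^q\le a^qQ+W\sum_{t\in\TT}t^{-2}\min(2at,\tau)^q\lesssim a^2\bigl(Q+\tau^{q-2}W\bigr),
\]
because the terms of the sum over $t$ decay geometrically on both sides of $\tau/2a$. So the sample satisfies the assumptions of Lemma \ref{chain} with
\[
A^2=C_p\bigl(Q+\tau^{q-2}W\bigr)+n^{-q/2}\sum_i\|X_i\|_2^q .
\]
Apply that lemma conditionally to a constant multiple of $\varphi_\tau$, and use $\E A^2\lesssim N$.
\end{proof}

\section{Approximation of marginals and norms of random matrices}\label{s:upper}

\begin{theorem}[Deviation]\label{dev}
Let $1\le p\le q$ with $(p,q)\ne(2,2)$, and let $n\ge2$ and $K\ge1$. Suppose that independent vectors $X_i$ satisfy \eqref{H}, and put $\mu=N/M^q$. Then
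\[
N\,\E D_N\lesssim\sqrt{nN}\,K^{(p-q/2)_+}+nK^p+M^p\bigl(1+\Psi(\log n,\mu)\bigr).
\]
\end{theorem}

\begin{proof}
By symmetrization, $N\,\E D_N\le2S(|\cdot|^p)$. We use the decomposition \eqref{decomp}, whose first term is controlled by Lemma \ref{bottom}. Summing \eqref{Gamma} gives
\begin{equation}\label{sumG}
\sum_{t\in\TT}\Gamma(t)\lesssim
\begin{cases}
\sqrt{nN}\,K^{p-q/2},&q>2p-2,\\
M^p\sqrt{\mu\log n},&q<2p-2.
\end{cases}
\end{equation}
By \eqref{psi1}, both quantities are within the claimed bound.

\emph{Case $p<2$.} Here $q>2p-2$. By Lemma \ref{level} and \eqref{psi1}, $S(\psi_t)\lesssim\Gamma(t)+t^pd(t)$. It remains to note that $\sum_{t\in\TT}t^pd(t)\lesssim nK^p$.

\emph{Case $p=2<q$.} We use the notation of Proposition \ref{large}. For $|u|\le M$, the sum of $\psi_t(u)$ over the levels $t\ge t_0$ lies between $0$ and $u^2\one_{\{|u|>t_0\}}$. So these levels contribute $\lesssim M^2$. For the other levels we use $S(\psi_t)\lesssim\Gamma(t)+t^2d(t)$, the bound \eqref{sumG}, and
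\[
\sum_{t\in\TT,\ t<t_0}t^2d(t)\lesssim M^2\log^2b_0\lesssim M^2(1+\sqrt\rho)=M^2+\sqrt{nN}\,K^{2-q/2}.
\]

\emph{Case $p>2$.} If $q\ne2p-2$, the dense levels are controlled by \eqref{sumG}. If $q=2p-2$, Proposition \ref{dense} bounds their contribution, together with that of $\varphi_K$, by a multiple of $M\sqrt{N\log n}=M^p\sqrt{\mu\log n}$.

Let $t=M/a$ be a sparse level. Then $d(t)\le2a^2\log n$, $\mu(t)=a^q\mu$ and $a^{q-2}\mu\le\log n$. By Lemma \ref{level} and \eqref{psi2},
\[
S(\psi_t)\lesssim M^pa^{2-p}\,\Psi(\log n,a^{q-2}\mu)\lesssim M^pa^{2-p}(1+\log a)\,\Psi(\log n,\mu).
\]
The numbers $a\ge1$ run through a geometric progression with ratio $2$. So these terms add up to $\lesssim M^p\Psi(\log n,\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(i)}]
Divide the vectors by $\max(K,L,1)$ and adjust $\eps$ accordingly. By the first remark after the theorem, we may assume that \eqref{H} holds with $K=1$. Let $N\ge RN_*$ with $R\ge1$. It suffices to show that $\E D_N\lesssim\eps/\sqrt R$.

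For $p=q=2$ this is Rudelson's bound $\E D_N\lesssim\sqrt{n\log n/N}+n\log n/N$ \cite{R}. For vectors that are not identically distributed, the same bound follows from the matrix Bernstein inequality \cite[Theorem 6.1.1]{Tr}.

In all other cases we use Theorem \ref{dev}. Put $\theta=\eps n^{(q-p)/2}$ and $\mu=Nn^{-q/2}$, so that $\theta\mu=\eps Nn^{-p/2}$. The assumption on $N$ gives
\[
n/N\le\eps^2/R,\qquad\log n\le\theta\mu\log(1+\theta)/R .
\]
Since $\log(1+\theta)\lesssim\log n$, it also gives $n^{p/2}/N\lesssim\eps/R$. Only the term with $\Psi$ remains. By concavity of the logarithm, $\Psi(d/R,\mu)\le\Psi(d,\mu)/\sqrt R$. Therefore
\[
\Psi(\log n,\mu)\le\frac{\theta\mu}{\sqrt R}\cdot\frac{\log(1+\theta)}{\log\bigl(1+\sqrt{\theta\log(1+\theta)}\bigr)} .
\]
The last fraction is bounded, since it tends to $1$ as $\theta\to0$ and to $2$ as $\theta\to\infty$. Thus $n^{p/2}\Psi(\log n,\mu)/N\lesssim\eps/\sqrt R$.
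\end{proof}

\begin{proof}[Proof of Theorem \ref{unbdd}]
We may assume that $L=1$ and, by decreasing $q$, that $q\le2p$. Put $Z_i=\|X_i\|_2^p$ and define $M$ by $M^p=\max(2\,\E\max_iZ_i,\,2^{p/2})$. Then $\PP\{\max_iZ_i\le M^p\}\ge1/2$. Considering the first index with $Z_i>M^p$ and using independence, we get
\begin{equation}\label{tail}
\sum_i\E Z_i\one_{\{Z_i>M^p\}}\le2\,\E\max_iZ_i\le M^p .
\end{equation}
So replacing $X_i$ by $X_i\one_{\{\|X_i\|_2\le M\}}$ changes $N\,\E D_N$ by at most $2M^p$. It remains to show that the truncated vectors satisfy
\[
N\,\E D_N\lesssim M^p+n^{1-p/q}N^{p/q}.
\]
For this we may replace $n$ by $\min(n,M^2)$. Then \eqref{H} holds with $K=M/\sqrt n\ge1$, and Theorem \ref{dev} applies. Put $b=(N/n)^{1/q}$. We have $nK^p\le M^p$ and
\[
\sqrt{nN}\,K^{p-q/2}=nb^{q/2}K^{p-q/2}\le nb^p+nK^p,\qquad nb^p=n^{1-p/q}N^{p/q}.
\]
Let $\beta=(q-p)/2p$. If $\mu\le n^{-\beta}$, then $\Psi(\log n,\mu)\lesssim1$. Otherwise we use \eqref{psi1} and $M^p=(N/\mu)^{p/q}$ to get
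\[
M^p\Psi(\log n,\mu)\lesssim N^{p/q}\bigl(\mu^{1/2-p/q}+\mu^{-p/q}\bigr)\log n\lesssim N^{p/q}n^{\beta p/q}\log n\lesssim N^{p/q}n^{1-p/q}.
\]
Here we used that both exponents of $\mu$ lie in $[-p/q,0]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{norms}]
Let $L=1$ and define $M$ as in the last proof. By \eqref{tail}, the rows longer than $M$ contribute at most $M^p$. To the truncated rows apply Theorem \ref{unbdd} with $n=M^2$. We obtain
\[
\E\|A\|_{\ell_2\to\ell_p}^p\lesssim N+M^p+\max(N,M^2)\lesssim N+\E\max_i\|X_i\|_2^p .\qedhere
\]
\end{proof}

\section{Optimality of the sample size}\label{s:lower}

\begin{proof}[Proof of Theorem \ref{main}{\rm(ii)}]
We use two distributions.

\emph{Step 1: Random signs.} Let $\nu=n-1$ and $X_i=c_0(1,\eta_i)$, where $\eta_i$ is uniform on $\{-1,1\}^\nu$. By Khintchine's inequality, \eqref{hyp} holds with $K=L=1$ for a suitable $c_0=c_0(q)>0$. The function $h(u)=|2+u|^p-|2-u|^p$ is odd and nondecreasing, and $h'\ge1$ on $(-2,2)$. Testing the two vectors $(2,\pm y)/\sqrt5$ gives
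\[
D_N\gtrsim\sup_{\|y\|_2=1}\frac1N\sum_ih(\ip{\eta_i}{y}).
\]
Choose $y_j=\nu^{-1/2}\operatorname{sign}\sum_i\eta_{ij}$, breaking ties by independent fair coins. Let $Z_\beta$ denote $\nu^{-1/2}$ times a sum of $\nu$ independent signs of mean $\beta$. Each $\ip{\eta_i}{y}$ is distributed as $Z_\beta$ with $\beta=N^{-1}\E|\sum_i\eta_{i1}|\gtrsim N^{-1/2}$.

We have $\E h(Z_0)=0$. If $Z'$ is $Z_\beta$ with one summand omitted, then
\[
\frac d{d\beta}\E h(Z_\beta)=\frac\nu2\,\E\bigl[h(Z'+\nu^{-1/2})-h(Z'-\nu^{-1/2})\bigr]\ge0 .
\]
For $0\le\beta\le\nu^{-1/2}$ we have $\E(Z')^2\le2$. So $|Z'|\le2$ with probability at least $1/2$, and the derivative is at least $\sqrt\nu/4$. It follows that $\E D_N\gtrsim\min(1,\sqrt{n/N})$.

Next, apply Jensen's inequality in $X_2,\dots,X_N$ and test $x=X_1/\|X_1\|_2$. This gives $N\,\E D_N\ge c_0^pn^{p/2}-1$. For bounded $n$, the previous estimate already gives $\E D_N\gtrsim n^{p/2}/N$. Thus for all $n\ge2$,
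\begin{equation}\label{signs}
\E D_N\gtrsim\min(1,\sqrt{n/N})+n^{p/2}/N .
\end{equation}
The Hoffmann-J{\o}rgensen inequality \cite[Theorem 6.20]{LT} gives
\[
\E D_N^2\lesssim(\E D_N)^2+(n^{p/2}/N)^2\lesssim(\E D_N)^2 .
\]
By the Paley--Zygmund inequality, this example proves the assertion whenever $\E D_N\ge2\eps$.

\emph{Step 2: Coordinate vectors.} By \eqref{signs}, we may now assume that $N\ge c_1n/\eps^2$ and $N\ge c_1n^{p/2}/\eps$, where $c_1=c_1(p,q)>0$. If $p<2$, or if $n$ is below a given absolute constant, then $N_*\lesssim n/\eps^2$. So for small $c$, the assumption $N\le cN_*$ forces $p\ge2$, forces $n$ to be large, and implies
\begin{equation}\label{regime}
\theta\mu\log(1+\theta)\le2c\log n,\qquad\text{where }\theta=\eps n^{(q-p)/2},\quad\mu=Nn^{-q/2}.
\end{equation}

Let $X_i$ take each of the values $\sqrt n\,e_1,\dots,\sqrt n\,e_n$ with probability $n^{-q/2}$, and the value $0$ otherwise. Then $\E|\ip{X_i}{x}|^q=\|x\|_q^q\le1$ for unit vectors $x$. Let $N_j$ be the number of sample points equal to $\sqrt n\,e_j$. It is binomial with mean $\mu\le N/8$, and
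\[
D_N\ge\frac{n^{p/2}}N\max_j(N_j-\mu).
\]
Put $\Delta=C_1\theta\mu$ with $C_1=\max(4,1/c_1)$. Since $\theta\mu=\eps Nn^{-p/2}$ and $\eps\le c$, we have $1\le\Delta\le N/8$.

For integers $\mu<k\le N/2$, Stirling's formula gives
\[
\PP\{N_j=k\}\ge\frac1{\sqrt{8k}}\Bigl(\frac\mu k\Bigr)^k\Bigl(\frac{N-\mu}{N-k}\Bigr)^{N-k}
\ge\frac1{\sqrt{8k}}\Bigl(\frac{\mu(N-k)}{k(N-\mu)}\Bigr)^{k-\mu}
\ge\frac1{\sqrt{8k}}\Bigl(\frac\mu k\Bigr)^{2(k-\mu)}.
\]
The middle inequality is the nonnegativity of relative entropy. Sum over $k\in[\mu+\Delta',\mu+2\Delta']$, where $\Delta'=\max(\Delta,\sqrt\mu)\le N/8$. This interval contains at least $\Delta'/2$ integers, each at most $3(\Delta')^2$. For an absolute constant $c_2>0$ we get
\[
\PP\{N_j\ge\mu+\Delta\}\ge c_2\exp\bigl(-8\Delta\log(1+\Delta/\mu)\bigr)\ge c_2\,n^{-16cC_1^2}\ge\frac1n .
\]
Here we used \eqref{regime}, and then that $c$ is small and $n$ is large.

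Multinomial counts satisfy $\PP\{\max_jN_j<s\}\le\prod_j\PP\{N_j<s\}$ for every $s$ \cite{Ma}. Hence $D_N\ge n^{p/2}\Delta/N\ge4\eps$ with probability at least $1-1/e$. This implies both assertions.
\end{proof}

\end{document}
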